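\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hm}{\mathcal{H}}

\begin{document}

\title{Maximal representations and infinite dimensional Hermitian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duchesne, L\'ecureux and Pozzetti proved that a maximal representation of a lattice in $SU(n,1)$ into $PU(p,\infty)$ preserves a finite dimensional subspace when $p\leq 2$. The case of larger $p$ was left open. We prove the statement for every $p$, and for $n\geq 2$ we determine the representations. We also show that for $n\geq2$ there are no maximal representations into $PO^+(2,\infty)$. These two results cover all irreducible Hermitian symmetric spaces of infinite dimension and finite rank.
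\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a lattice in $SU(n,1)$, $n\geq 1$. Let $\rho$ be an action of $\Gamma$ by holomorphic isometries on a Hermitian symmetric space $\X$ of noncompact type and finite rank $r$. Pulling back the bounded K\"ahler class and averaging gives a real number $\tau(\rho)$, the \emph{Toledo invariant}, which satisfies
\begin{equation}\label{mw}
|\tau(\rho)|\leq r.
\end{equation}
The action is called \emph{maximal} when (\ref{mw}) is an equality. The definition does not require $\X$ to be finite dimensional. There are two kinds of irreducible examples of infinite dimension, see \cite{DLP}: the spaces associated to $PU(p,\infty)$, of rank $p$, and the space associated to $PO^+(2,\infty)$, of rank two.

In finite dimension much is known. For $n=1$ a maximal representation preserves a subdomain of tube type \cite{BIW10}. For $n\geq2$ rigidity was proved for targets of rank one in \cite{Cor,BI08,KM08}, and for uniform lattices and classical targets by Koziarz and Maubon \cite{KM17}. Pozzetti \cite{Poz} treated all lattices and targets $SU(p,q)$, up to possible factors of tube type. Her structure theorem rests on Hamlet's results on the holomorphicity and classification of tight maps \cite{Ham13,Ham14}.

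The infinite dimensional theory was begun by Duchesne, L\'ecureux and Pozzetti \cite{DLP}. They showed that a maximal representation into $PU(p,\infty)$ preserves a finite dimensional subspace if $p\leq2$. For $p>2$ they could construct the necessary boundary map only under a Zariski density assumption, so that in this range they could only exclude Zariski dense representations. The general case remained open even for surface groups. We settle it here.

\begin{thm}\label{main}
Let $\Gamma$ be a lattice in $SU(n,1)$, $n\geq1$, and let $\rho\colon\Gamma\to PU(p,\infty)$ be maximal, $p\geq1$. Then $\rho(\Gamma)$ preserves a nondegenerate subspace $E$ of signature $(p,np)$.

If $n\geq2$ then, up to complex conjugation, there is an isometry $E\simeq\C^{1,n}\otimes\C^p$ such that each $\rho(\gamma)$ is represented by
$$(\gamma\otimes u(\gamma))\oplus u'(\gamma)$$
with $u(\gamma)\in U(p)$ and $u'(\gamma)\in U(E^\perp)$. In particular there is a $\rho$-equivariant totally geodesic embedding of the complex hyperbolic space which is (anti-) holomorphic.
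\end{thm}

No reduction to finite dimension is possible for the remaining space. Indeed, \cite{DLP} contains maximal representations of a lattice in $SU(1,1)$ into $PO^+(2,\infty)$ that preserve no proper totally geodesic subspace. We show that this is special to $n=1$.

\begin{thm}\label{bonus}
A lattice in $SU(n,1)$, $n\geq2$, has no maximal representation into $PO^+(2,\infty)$.
\end{thm}

\subsection{Outline of the paper and the proof}
The plan resembles Hamlet's treatment of tight homomorphisms of $\mathfrak{su}(n,1)$ in \cite{Ham14}. He restricts to a tightly embedded $\mathfrak{su}(1,1)$, confines its image to a subalgebra of tube type, and then compares dimensions. A lattice has no such subalgebra. We therefore restrict a boundary map to the boundaries of the tightly embedded discs, the \emph{chains}. Each chain is confined to a subspace of dimension $2p$, and this bounds the dimension of the whole image.

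The obstacle is the existence of the boundary map, since the Shilov boundary is not compact. In section 2 we replace it by its weak closure. The group acts continuously on this compact space, a fact that goes back to Krein \cite{Kr}. The K\"ahler cocycle extends to it as an invariant Borel cocycle with the same bound. The extension is by radial limits, as in Clerc's work \cite{Cl} in finite dimension.

In section 3 we use amenability to get a boundary map with values in probability measures on the weak closure. Following Burger and Iozzi \cite{BI08} we express $\tau(\rho)$ as an integral over chains. Maximality then forces the measures to be point masses on the Shilov boundary. No density assumption is needed.

In section 4 we make the dimension count. Chains are used for the same purpose in \cite{DLP}.

In section 5 we show that for $n\geq2$ such a boundary map cannot exist when the target is of tube type. The argument does not depend on the dimension of the target. It uses the structure theory of functions of bounded variation.

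In section 6 we deduce the two theorems. One verification is deferred to the Appendix.

\section{Preliminaries}

\subsection{The two families}
Let $V$ be a separable Hilbert space. For each family we define a group $G$, a domain $D$ with origin $o$, a compact metrizable space $K$, the Shilov boundary $S\subset K$, the rank $r$ and a kernel $h$.

\emph{Type I.} Here $V$ is complex, and we allow any dimension $\dim V\geq p$. The group $G$ is the projective unitary group of the form $|v|^2-|w|^2$ on $\C^p\oplus V$. Let $K$ be the set of linear maps $x\colon\C^p\to V$ of operator norm at most one, with the weak topology. We identify $x$ with its graph, a $p$-plane on which the form is nonnegative. The domain $D$ is given by operator norm less than one. The set $S$ consists of the isometries, that is, the isotropic $p$-planes. We put $r=p$ and
$$h(x,y)=\det(1-y^*x).$$

\emph{Type IV.} Here $V$ is real and infinite dimensional, and $\R^2\oplus V$ carries the form $|v|^2-|w|^2$. On $V\otimes\C$ we have the bilinear product $z\cdot z'$ and the Hermitian product $\langle z,z'\rangle=z\cdot\bar z'$. We identify a pair $x=(z,\Delta)\in(V\otimes\C)\times\C$ with the complex line spanned by
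$$v(x)=\Big(\frac{1+\Delta}2,\ \frac{i(1-\Delta)}2,\ z\Big).$$
For $x=(z,\Delta)$ and $y=(z',\Delta')$, twice the indefinite Hermitian product of $v(x)$ and $v(y)$ is
$$h(x,y)=1-2\langle z,z'\rangle+\Delta\bar\Delta'.$$
The domain $D$ is the Lie ball, given by $\Delta=z\cdot z$, $|\Delta|<1$ and $h(x,x)>0$. The group $G=PO^+(2,\infty)$ is induced by the real isometries of the form that preserve $D$, and $r=2$. We let
$$K=\{(e^{i\theta}b,e^{2i\theta}):\theta\in\R,\ b\in V,\ |b|\leq1\},$$
with the weak topology. For such a point $v(x)=e^{i\theta}(\cos\theta,\sin\theta,b)$. Thus $K$ is the set of real lines on which the form is nonnegative. The subset $S$ is given by $|b|=1$.

Every $x\in K$ has a \emph{dilation} $\tilde x\in S$ over a larger Hilbert space. In type I we take $\tilde x=(x,(1-x^*x)^{1/2})$, with values in $V\oplus\C^p$. In type IV we replace $b$ by $(b,\sqrt{1-|b|^2})\in V\oplus\R$. When several points are dilated we use a new orthogonal summand for each.

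For $s\in\C$ let $sx$ be the scalar multiple in type I and $(sz,s^2\Delta)$ in type IV. If $x\in S$ and $|s|<1$ then $sx\in D$. For $x,y\in K\cup D$ define $\lambda_1,\dots,\lambda_r$ by
$$h(sx,y)=\prod_{j=1}^r(1-s\lambda_j).$$
These numbers are unchanged by dilation. Finitely many points of $S\cup D$ always lie in a finite dimensional domain of the same type. Hence the finite dimensional theory gives $|\lambda_j|\leq1$, with strict inequality if $x$ or $y$ lies in $D$. In type IV, for $x,y\in K$, we have explicitly
\begin{equation}\label{roots}
\lambda_{1,2}=e^{i(\theta-\theta'\pm d)},\qquad\cos d=b\cdot b'.
\end{equation}
We call $x$ and $y$ \emph{transverse} if $h(x,y)\neq0$.

\subsection{The cocycle}
For $x,y,z\in K\cup D$ put
$$c(x,y)=\frac2\pi\sum_{\lambda_j\neq1}\arg(1-\lambda_j),\qquad\beta(x,y,z)=c(x,y)+c(y,z)+c(z,x),$$
where the arguments lie in $(-\pi/2,\pi/2)$. On $D^3$ the function $\pi\beta$ is the K\"ahler area of the geodesic triangle \cite{CO}. We will use the following properties, which are immediate from the definition.
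\begin{itemize}
\item The function $c$ is bounded, Borel and antisymmetric, and $c(o,\cdot)=0$.
\item It is continuous for the norm topology at every transverse pair.
\item For all $x,y$ its value at $(sx,y)$, computed by the same formula, tends to $c(x,y)$ as $s\uparrow1$.
\item The restriction of $c(x,\cdot)$ to $D$ determines $h(x,\cdot)$ and hence $x$. So the functions $c(\cdot,w)$, with $w$ in a countable dense subset of $D$, separate the points of $K$.
\end{itemize}
The proof of the next lemma is in the Appendix.

\begin{lma}\label{inv}
The group $G$ acts on $K$ by homeomorphisms and preserves transversality. The cocycle $\beta$ is $G$-invariant on $(K\cup D)^3$.
\end{lma}

A triple with $\beta=r$ will be called \emph{maximal}.

\begin{lma}\label{bound}
Let $x,y,z\in K\cup D$.
\begin{enumerate}
\item We have $|\beta(x,y,z)|\leq r$, with strict inequality if $z\in D$. If $x$ and $y$ are not transverse then $|\beta(x,y,z)|\leq r-1$.
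\item In type I, a maximal triple lies in $S^3$. Any two of its members span a subspace of signature $(p,p)$ which contains the third.
\end{enumerate}
\end{lma}
\begin{proof}
If $z\in D$ we may move $z$ to $o$. Then $\beta=c(x,y)$ is a sum of at most $r$ numbers in $(-1,1)$, and of at most $r-1$ such numbers if $x$ and $y$ are not transverse. If $z\in K$ we dilate it and use $\beta(x,y,z)=\lim_{s\uparrow1}\beta(x,y,s\tilde z)$. This proves (1).

For (2), dilate all three points. By (1) we obtain a maximal triple of pairwise transverse isotropic $p$-planes in some $\C^{p,q}$. Such a triple spans a subspace of signature $(p,p)$, see \cite{CO} and \cite[Proposition 5.6]{BIW09}. Thus $\tilde z\subset\tilde x+\tilde y$. The right hand side projects to zero in the summand that was added for $z$, so $z\in S$. By symmetry $x,y\in S$.
\end{proof}

For $w\in D$ define
$$L_w(x,y)=r-\beta(x,y,w),\qquad L(x,y)=L_o(x,y)=r-c(x,y).$$
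Then $L_w>0$ and $L_w(x,y)+L_w(y,x)=2r$. The cocycle identity gives
\begin{equation}\label{add}
L_w(x,y)+L_w(y,z)=L_w(x,z)\quad\text{if $(x,y,z)$ is maximal.}
\end{equation}

By \emph{tube type} we mean type IV, or type I with $V=\C^p$. In the second case $S=U(p)$ and we put $\Delta(x)=\det x$. We write $\|x-y\|$ for the Hilbert--Schmidt distance in type I and for $|z-z'|$ in type IV. The set $S$ is complete for this distance.

\begin{lma}\label{tube}
In tube type, transverse points $x,y\in S$ satisfy
$$\Delta(y)=e^{i\pi L(x,y)}\Delta(x),\qquad\|x-y\|\leq\pi L(x,y).$$
In type IV, transverse points $x=(z,\Delta)$ and $y$ of $K$ satisfy $1-|z|^2\leq\pi^2L(x,y)^2$.
\end{lma}
\begin{proof}
In all these cases $\lambda_j=e^{-i\vartheta_j}$ with $0<\vartheta_j<2\pi$. Therefore $\pi L(x,y)=\sum\vartheta_j$. Also $\prod\lambda_j=\Delta(x)\overline{\Delta(y)}$, which gives the first formula. In type I we have $\|x-y\|^2=\sum|1-\lambda_j|^2\leq\sum\vartheta_j^2$. In type IV we have
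$$|z-z'|^2+(1-|z|^2)+(1-|z'|^2)=\sum(1-\cos\vartheta_j)\leq\sum\vartheta_j^2.\qedhere$$
\end{proof}

\subsection{Chains}
Let $B$ be the unit sphere of $\C^n$. It is the Shilov boundary of type I with $p=1$ and $V=\C^n$, and we write $\beta_B$ for its cocycle. A \emph{chain} is the intersection of $B$ with a complex affine line that meets the open ball, oriented counterclockwise. Positively ordered triples on a chain have $\beta_B=1$. The group $SU(n,1)$ is transitive on such triples, and on pairs of distinct points.

For $\eta\in B$, Heisenberg coordinates $(\zeta,t)\in\C^{n-1}\times\R$ on $B\setminus\{\eta\}$ turn the chains through $\eta$ into the lines $\zeta=\text{const}$, oriented by $t$. We normalize them by means of $U(n)$, and write $W_\eta=\partial_t$ and $F^t_\eta$ for its flow.

If $\eta=(1,0)$ then the point $\xi=(\xi_1,\xi')$ has $\zeta=\xi'/(1-\xi_1)$. The chain through $\eta$ and $\xi$ has at $\eta$ the positive tangent vector
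\begin{equation}\label{tangent}
i(1,-\zeta).
\end{equation}
Let $\alpha$ be the standard contact form of $B$. By (\ref{tangent}), the positive tangent vectors of the chains through a given point fill the open half-space $\alpha>0$.

\section{Bounded cohomology and boundary maps}
We refer to \cite{Mon} for bounded cohomology. Let $\rho\colon\Gamma\to G$ be a homomorphism. The cocycle $\beta(\rho(\gamma_0)o,\rho(\gamma_1)o,\rho(\gamma_2)o)$ defines a class $\kappa_\rho\in H^2_b(\Gamma,\R)$, which does not depend on the basepoint.

The bounded cohomology of $\Gamma$, and the continuous bounded cohomology of $SU(n,1)$, are computed by invariant functions in $L^\infty(B^{\bullet+1})$. In this model the transfer map is the average over $\Gamma\backslash SU(n,1)$, and $H^2_{cb}(SU(n,1),\R)$ is spanned by $[\beta_B]$. The Toledo invariant is defined by requiring the transfer of $\kappa_\rho$ to be $\tau(\rho)[\beta_B]$, see \cite{BI08,DLP}. It is unchanged on passing to a subgroup of finite index. Complex conjugation changes its sign, so for a maximal representation we may assume $\tau(\rho)=r$.

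\begin{defi}
Let $\varphi\colon B\to K$ be measurable. A chain is \emph{good} if $\varphi$ sends almost every positively ordered triple on it to a maximal triple. The map $\varphi$ is \emph{monotone} if almost every chain is good.
\end{defi}

\begin{thm}\label{bdry}
Assume $\tau(\rho)=r$. Then there is a $\rho$-equivariant measurable map $\varphi\colon B\to K$, unique up to null sets. It is monotone and takes almost all of its values in $S$.
\end{thm}
\begin{proof}
The action of $\Gamma$ on $B$ is amenable and $K$ is compact and metrizable. So there is an equivariant measurable map $\xi\mapsto\mu_\xi$ from $B$ to the probability measures on $K$ \cite[Section 4.3]{Zim}. We take it to be Borel, and equivariant on an invariant conull set. Put
$$b(\xi_0,\xi_1,\xi_2)=\int\beta\,d(\mu_{\xi_0}\otimes\mu_{\xi_1}\otimes\mu_{\xi_2}).$$

\emph{Step 1: $b$ represents $\kappa_\rho$.} For $\gamma\in\Gamma$ let $\mu_\gamma$ be the point mass at $\rho(\gamma)o$. By Lemma \ref{inv} the formula for $b$ then defines an invariant bounded cocycle on the disjoint union $\Gamma\sqcup B$. This is an amenable $\Gamma$-space, so it also computes the bounded cohomology of $\Gamma$. The restrictions to $\Gamma$ and to $B$ are morphisms of resolutions and induce the canonical isomorphisms \cite[Chapter 7]{Mon}. The restriction to $\Gamma$ is the cocycle that defines $\kappa_\rho$.

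\emph{Step 2: the formula on chains.} For every triple in $B$ define
$$e(\xi_0,\xi_1,\xi_2)=r\beta_B(\xi_0,\xi_1,\xi_2)-\int_{\Gamma\backslash SU(n,1)}b(g\xi_0,g\xi_1,g\xi_2)\,dg,$$
where $dg$ is the invariant probability measure. This is an $SU(n,1)$-invariant alternating function, and it satisfies the cocycle identity everywhere. By Step 1 it is a coboundary in $L^\infty$. Invariant functions on $B^2$ are essentially constant, so $e=0$ almost everywhere.

We extend this to all distinct triples by the argument that \cite{Poz} attributes to Bucher. By transitivity on pairs, $e(\xi_0,\xi_1,\cdot)$ vanishes almost everywhere for \emph{every} pair of distinct points. The cocycle identity with a generic fourth point then gives $e=0$ on every triple of distinct points.

Now take a positively ordered triple on a chain. Since $\beta\leq r$, it follows that for almost every chain and almost every positively ordered triple $(\xi_0,\xi_1,\xi_2)$ on it, $\mu_{\xi_0}\otimes\mu_{\xi_1}\otimes\mu_{\xi_2}$ is concentrated on maximal triples.

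\emph{Step 3: the measures are point masses.} Let $C$ be such a chain. By Fubini's theorem we can fix $\xi\in C$ and $a\in K$ with the following property. For almost all $\eta<\eta'$ in the oriented line $C\setminus\{\xi\}$, the triple $(a,y,y')$ is maximal for $\mu_\eta\otimes\mu_{\eta'}$-almost all $(y,y')$. By (\ref{add}) we then have $L_w(a,y)<L_w(a,y')$ for $w\in D$.

Fix $w$. Let $I_\eta$ be the interior of the smallest closed interval that contains the $\mu_\eta$-essential range of $L_w(a,\cdot)$. The intervals $I_\eta$ and $I_{\eta'}$ are disjoint for almost every pair. So each rational number lies in $I_\eta$ only for a null set of $\eta$, and almost every $I_\eta$ is empty.

We apply this to $w=o$ and to a countable dense set of $w$. We have
$$L_o(a,y)-L_w(a,y)=c(y,w)+c(w,a).$$
So for almost every $\eta\in C$ all these functions $c(\cdot,w)$ are $\mu_\eta$-essentially constant. They separate points, so $\mu_\eta$ is the mass at a point $\varphi(\eta)$. The map $\varphi$ is equivariant and, by Step 2, monotone. The average of two equivariant families of measures is again such a family, and so consists of point masses. This gives uniqueness.

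\emph{Step 4: the values lie in $S$.} In type I this is Lemma \ref{bound}(2). In type IV, take $N$ independent random points on a good chain. By (\ref{add}) the values of $L$ on the images of cyclically consecutive points add up to $4$. By Lemma \ref{tube}, at most $4/\varepsilon$ of the images have $1-|z|^2>\pi^2\varepsilon^2$. As $N$ is arbitrary, this inequality holds only on a null subset of the chain. This is so for every $\varepsilon>0$.
\end{proof}

\section{Reduction to finite dimension}

\begin{thm}\label{finite}
Let $G$ be of type I, let $\tau(\rho)=p$, and let $\varphi$ be the map of Theorem \ref{bdry}. There is a smallest subspace $E\subset\C^p\oplus V$ containing almost every $\varphi(\xi)$, and it is finite dimensional. It is $\rho(\Gamma)$-invariant and nondegenerate, of signature $(p,q)$ with $q\geq p$. If $n=1$ then $q=p$.
\end{thm}
\begin{proof}
By monotonicity and Lemma \ref{bound}(2),
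\begin{equation}\label{span}
\varphi(F^t_\eta\xi)\subset\varphi(\xi)+\varphi(\eta)\quad\text{for almost all }(\xi,\eta,t).
\end{equation}
Let $m=2n-1$. The maps $F^t_\eta$ preserve null sets, so we may apply (\ref{span}) $m$ times. For almost all $(\xi,\eta_1,\dots,\eta_m)$ and almost all $t\in\R^m$ we obtain
$$\varphi\big(F^{t_m}_{\eta_m}\cdots F^{t_1}_{\eta_1}\xi\big)\subset E_0:=\varphi(\xi)+\varphi(\eta_1)+\dots+\varphi(\eta_m).$$
The positive multiples of the vectors $W_\eta(\xi)$ fill a half-space. So we may choose the tuple so that, in addition, $W_{\eta_1}(\xi),\dots,W_{\eta_m}(\xi)$ is a basis of $T_\xi B$. The map $t\mapsto F^{t_m}_{\eta_m}\cdots F^{t_1}_{\eta_1}\xi$ is then a local diffeomorphism at $0$. Hence $\varphi\subset E_0$ almost everywhere on a nonempty open set $U$.

The action of $\Gamma$ on $B$ is minimal, so finitely many translates $\gamma_iU$ cover $B$. The finite dimensional space $\sum\rho(\gamma_i)E_0$ thus contains almost every $\varphi(\xi)$. Let $E$ be a subspace of least dimension with this property. The property passes to intersections, so $E$ is the smallest such subspace, and it is therefore invariant.

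For almost every pair, $\varphi(\xi)+\varphi(\eta)$ is a subspace of $E$ of signature $(p,p)$. Its orthogonal complement is negative definite, which gives the claim on the signature. If $n=1$ then (\ref{span}) shows that $E=\varphi(\xi)+\varphi(\eta)$.
\end{proof}

\section{The key case of tube type}
In this section we prove the following.

\begin{thm}\label{none}
If $n\geq2$ and $S$ is of tube type, there is no monotone map $\varphi\colon B\to S$.
\end{thm}

Assume that $\varphi$ is such a map. We may take it to be Borel.

\subsection{The restriction to a chain}

\begin{lma}\label{curve}
On a good chain $C$ the map $\varphi$ agrees almost everywhere with a map $\psi=\psi_C\colon C\to S$ that has the following properties.
\begin{enumerate}
\item It has total variation at most $2\pi r$ in norm. In particular it has one-sided limits $\psi(t\pm)\in S$, and we may take $\psi(t)=\psi(t+)$.
\item If $t_1,t_2,t_3$ are positively ordered, then $(\psi(t_1\pm),\psi(t_2\pm),\psi(t_3\pm))$ is maximal for every choice of signs. In particular its members are pairwise transverse.
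\item For $a\in S$ the limit of $c(\psi(s),a)$ as $s\uparrow t$ exists. It depends only on $a$ and on the point $\psi(t-)$, and not on the chain.
\end{enumerate}
\end{lma}
\begin{proof}
By sampling independently we find a countable dense set $A\subset C$ on which every positively ordered triple is sent to a maximal one, and such that the same is true of $A\cup\{t\}$ for almost every $t$. By (\ref{add}), $L(\varphi(s),\varphi(s'))$ is a positive additive function of the arcs $[s,s']$ with endpoints in $A$. Its total is $2r$.

By Lemma \ref{tube} the map $\varphi|_A$ has variation at most $2\pi r$. Let $\psi(t)$ be its limit from the right at $t$. All but countably many $t$ lie in arcs on which the additive function is arbitrarily small. For such $t$, if $A\cup\{t\}$ is as above, Lemma \ref{tube} gives $\varphi(t)=\psi(t)$. This proves (1).

For (2) it suffices to show that one-sided limits at distinct points $t,t'$ are transverse, since $c$ is continuous at transverse pairs. Choose points $a_i\in A$ such that $a_1,t,a_2,a_3,a_4,t',a_5,a_6$ are in cyclic order. Let $s\in A\cap(a_1,a_2)$ and $s'\in A\cap(a_4,a_5)$. For $w,w'\in D$, (\ref{add}) gives
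\begin{align*}
L_w(\varphi(s),\varphi(s'))&\leq L_w(\varphi(a_1),\varphi(a_5)),\\
L_{w'}(\varphi(s'),\varphi(s))&\leq L_{w'}(\varphi(a_4),\varphi(a_2)).
\end{align*}
Take $w=\sigma\varphi(a_6)$ and $w'=\sigma\varphi(a_3)$. Both right hand sides tend to $0$ as $\sigma\uparrow1$. So for a fixed $\sigma$ close to $1$, and all such $s,s'$,
$$\beta(\varphi(s),\varphi(s'),w)-\beta(\varphi(s),\varphi(s'),w')\geq2r-1.$$
The term $c(\varphi(s),\varphi(s'))$ cancels on the left, so the inequality passes to the one-sided limits at $t$ and $t'$. By Lemma \ref{bound}(1) these limits are transverse.

For (3) put $y=\psi(t-)$. For every $y'\in S$ the inequality $\beta(\psi(s),y',a)\leq r$ reads
$$c(y',a)\leq c(\psi(s),a)+L(\psi(s),y').$$
Since $\psi(s)$ is transverse to $y$, we have $L(\psi(s),y')\to L(\psi(s),y)$ as $y'\to y$ in norm. Moreover $L(\psi(s),y)=\lim_{s'\uparrow t}L(\psi(s),\psi(s'))$. This tends to $0$ as $s\uparrow t$, because $L$ is additive and bounded along $\psi$. Hence
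$$\limsup_{y'\to y}c(y',a)\leq\liminf_{s\uparrow t}c(\psi(s),a).$$
As $\psi(s)\to y$, the limit in (3) exists and equals the left hand side.
\end{proof}

\subsection{Functions of bounded variation}
Let $u_1,u_2,\dots$ be the real and imaginary parts of $\Delta\circ\varphi$ and of the coordinates of $\varphi$ in an orthonormal basis. For almost every $\eta$, almost every chain through $\eta$ is good. By Lemmas \ref{tube} and \ref{curve}(1), the derivative $W_\eta u_i$ is then a measure on $B\setminus\{\eta\}$. These fields $W_\eta$ span every tangent space, so each $u_i$ has bounded variation on $B$.

Let $\Hm$ be the Hausdorff measure of dimension $2n-2$. We use three facts about a function $u$ of bounded variation, from \cite[Theorems 3.77, 3.78, 3.107, 3.108]{AFP}. They are stated there for parallel lines, and we apply them in Heisenberg coordinates.
\begin{enumerate}
\item[(a)] Up to an $\Hm$-null set, the jump set $J_u$ lies in countably many $C^1$ hypersurfaces. On any $C^1$ hypersurface $\Sigma$, the function $u$ has two one-sided traces $\Hm$-almost everywhere. Up to a null set they differ exactly on $\Sigma\cap J_u$. The derivative $Du$ is the sum of a diffuse part $\tilde Du$ and a jump part. The jump part is carried by $J_u$ and is normal to it.
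\item[(b)] Fix $\eta$ and $\Sigma$. For $\Hm$-almost every $x\in\Sigma$ at which $W_\eta$ is transverse to $\Sigma$, the one-sided essential limits of $u$ at $x$ along the chain through $x$ and $\eta$ are the two traces, in the order in which the chain crosses $\Sigma$.
\item[(c)] The measure $\tilde Du(W_\eta)$ is the integral, over the chains through $\eta$, of the diffuse parts of the derivatives of the restrictions of $u$. On almost every such chain, the continuous values of the restriction are the approximate limits of $u$.
\end{enumerate}
In (b) we may also require the chain to avoid any given null family of chains through $\eta$, since near $x$ the hypersurface is a graph over the space of these chains.

Let $J=\bigcup_iJ_{u_i}$. The measure $\Hm$ is $\sigma$-finite on $J$. At $\Hm$-almost every $x\in J$ we have a unit normal $\nu(x)$, chosen measurably, and two \emph{distinct} sequences of traces $(u_i^-(x))_i$ and $(u_i^+(x))_i$. The sign $+$ refers to the side into which $\nu(x)$ points.

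\begin{lma}\label{jump}
At $\Hm$-almost every point of $J$, the normal $\nu$ is orthogonal to $\ker\alpha$.
\end{lma}
\begin{proof}
Assume that the set $J^*$ where this fails has positive measure. For $x\in J^*$ divide $B\setminus\{x\}$ into the sets $B_x^+$, $\Pi_x$ and $B_x^-$ of those $\eta$ for which the inner product of $W_\eta(x)$ with $\nu(x)$ is positive, zero or negative. By (\ref{tangent}), in Heisenberg coordinates at $x$ we have $\Pi_x=P\times\R$, where $P$ is a real affine hyperplane of $\C^{n-1}$. The sets $B_x^\pm$ are its two sides. We will show that uncountably many of the hypersurfaces $\Pi_x$ lie in $J$ up to null sets, and that this is impossible.

\emph{Step 1: a function that separates $B_x^+$ from $B_x^-$.} For almost every $\eta$, almost every chain $C$ through $\eta$ is good and has $\psi_C(\eta)=\varphi(\eta)$. We apply (b) for each such $\eta$ and then use Fubini's theorem on $J^*\times B$. The conditions involved are expressed by approximate limits along chains, and so are measurable.

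We find that for $\Hm$-almost every $x\in J^*$ the following holds. There are distinct points $a^-,a^+\in S$, with coordinates $u_i^-(x)$ and $u_i^+(x)$. For almost every $\eta\in B_x^\pm$ the chain $C$ through $x$ and $\eta$ is good, and
$$\psi_C(\eta)=\varphi(\eta),\qquad\psi_C(x-)=a^\mp,\qquad\psi_C(x+)=a^\pm.$$
Fix such an $x$ and put
$$g(y)=c(y,a^-)-c(y,a^+),\qquad M=\sup_Dg,\qquad m=\inf_Dg.$$
We have $g(o)=0$, and $g$ does not vanish identically on $D$ because $a^-\neq a^+$. So $m<M$.

Let $\eta\in B_x^+$ be as above, and let $s$ and $s'$ lie just before and just after $x$ on $C$. For $w\in D$,
$$\beta(\psi(s),\psi(s'),w)\leq r=\beta(\psi(s),\psi(s'),\varphi(\eta)).$$
Cancel $c(\psi(s),\psi(s'))$ and let $s,s'\to x$. By Lemma \ref{curve}(2) the point $\varphi(\eta)$ is transverse to $a^\pm$, so the limit gives $g(w)\leq g(\varphi(\eta))$. On $B_x^-$ the roles of $a^\pm$ are exchanged. Thus
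\begin{equation}\label{sides}
g\circ\varphi\geq M\ \text{ a.e. on }B_x^+,\qquad g\circ\varphi\leq m\ \text{ a.e. on }B_x^-.
\end{equation}

\emph{Step 2: $\Hm$-almost every point of $\Pi_x$ lies in $J$.} Otherwise, by (a), there is a set of $y\in\Pi_x$ of positive measure at which the two traces of every $u_i$ agree. The hypersurface $\Pi_x$ contains the chain through $x$ and $y$, apart from $x$. So $T_y\Pi_x\neq\ker\alpha$, and the half-space $\alpha>0$ at $y$ contains vectors pointing to either side of $\Pi_x$.

Apply (b) to a countable dense set of points $\eta$ through which almost every chain is good. For almost every $y$ as above we obtain good chains $C_1$ and $C_2$ through $y$ with these properties:
\begin{itemize}
\item $C_1$ arrives at $y$ from $B_x^+$ and $C_2$ arrives from $B_x^-$;
\item (\ref{sides}) holds almost everywhere on both chains;
\item $\psi_{C_1}(y-)=\psi_{C_2}(y-)$.
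\end{itemize}
By Lemma \ref{curve}(3) the functions $g\circ\psi_{C_1}$ and $g\circ\psi_{C_2}$ have the same limit from the left at $y$. By (\ref{sides}) this limit is at least $M$ and at most $m$, a contradiction.

\emph{Step 3: if $x\neq x'$ then $\Hm(\Pi_x\cap\Pi_{x'})=0$.} Each $\Pi_x$ is a connected real analytic hypersurface with closure $\Pi_x\cup\{x\}$. By the formula for $\zeta$, this closure is the zero set in $B$ of a real polynomial. So if the intersection had positive measure, then $\Pi_x\cup\{x\}=\Pi_{x'}\cup\{x'\}$.

In Heisenberg coordinates at $x$, the set $P\times\R$ would then contain every chain through $x'$ that is orthogonal to $\nu(x')$, apart from the point $x$. The tangent vectors of these chains at $x'$ span a space of dimension $2n-2$. On the other hand, a chain that does not pass through $x$ projects to a round circle in a complex affine line of $\C^{n-1}$. If the circle lies in $P$, so does the line. The complex lines in $P$ have their directions in a subspace of real dimension $2n-4$. So the tangent vectors span a space of dimension at most $2n-3$, a contradiction.

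The set $J^*$ has positive measure and $2n-2>0$, so Steps 1 and 2 apply to uncountably many $x$. By Step 3, $J$ then contains uncountably many essentially disjoint sets of positive $\Hm$-measure. This contradicts $\sigma$-finiteness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{none}]
Let $u=\Delta\circ\varphi$, a function of bounded variation with values in the unit circle. By Lemmas \ref{tube} and \ref{curve}(2), on a good chain $u$ is locally of the form $e^{i\vartheta}$ with $\vartheta$ increasing. The diffuse part of its derivative along the chain is therefore $iu$ times a positive measure.

Write $-i\bar u\,\tilde Du=\omega\,|\tilde Du|$, where $u$ is represented by its approximate limits and $\omega$ is a measurable field of complex covectors. By (c), $\omega(W_\eta)\geq0$ holds $|\tilde Du|$-almost everywhere, simultaneously for a countable dense set of $\eta$. So $\omega$ is real and nonnegative on the half-space $\alpha>0$, and hence vanishes on $\ker\alpha$. By Lemma \ref{jump} the jump part of $Du$ also vanishes on $\ker\alpha$.

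Thus $Yu=0$ in the sense of distributions for every smooth vector field $Y$ tangent to $\ker\alpha$. For $n\geq2$ these fields and their brackets span $TB$, so $u$ is essentially constant. By Lemma \ref{tube} we then have $L(\varphi(s),\varphi(s'))\in2\Z$ for almost every pair on almost every chain. But among $N$ generic points of a good chain, two consecutive ones have $0<L\leq2r/N$. This is a contradiction when $N>r$.
\end{proof}

\section{Proof of the main theorems}
We recall the finite dimensional result that we need. It is here that the holomorphicity and classification of tight maps enter.

\begin{thm}[{\cite[Corollary 1.4]{Poz}}]\label{poz}
Let $\Gamma$ be a lattice in $SU(n,1)$, $n\geq2$, and let $\rho\colon\Gamma\to SU(p,q)$, $p\leq q$, have $\tau(\rho)=p$. Assume that no invariant subspace of $\C^{p,q}$ has signature $(k,k)$ with $k\geq1$. Then $\C^{p,q}$ has a subspace $\C^{1,n}\otimes\C^p$ such that $\rho$ is the product of the standard action on this subspace and a homomorphism into the compact centralizer of that action.
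\end{thm}

\begin{proof}[Proof of Theorem \ref{bonus}]
We may assume $\tau(\rho)=2$. Theorem \ref{bdry} gives a monotone map into $S$, which contradicts Theorem \ref{none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\tau(\rho)=p$. Let $\varphi$ and $E$ be given by Theorems \ref{bdry} and \ref{finite}. For $n=1$ there is nothing more to prove, so let $n\geq2$.

Taking the basepoint in $E$, we see that the induced homomorphism $\rho_E\colon\Gamma\to PU(E)$ has Toledo invariant $p$. The group of pairs $(\gamma,g)\in\Gamma\times SU(E)$ with $[g]=\rho_E(\gamma)$ is a finite central extension of $\Gamma$. It is finitely generated and linear, hence residually finite. So $\rho_E$ lifts to $SU(E)$ on a subgroup $\Gamma'$ of finite index.

Suppose that $\Gamma'$ preserves a subspace $E_1\subset E$ of signature $(k,k)$, $k\geq1$. Choose a basepoint adapted to the splitting of $E$ into $E_1$ and its orthogonal complement. On the orbit of this point, $\beta$ is the sum of the cocycles of the two summands. The Toledo invariants of the summands are at most $k$ and $p-k$, and they add up to $p$. So $\Gamma'\to PU(E_1)$ has Toledo invariant $k$. This contradicts Theorems \ref{bdry} and \ref{none}.

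Theorem \ref{poz} therefore applies to $\Gamma'$ and gives a subspace $\C^{1,n}\otimes\C^p\subset E$. Let $\ell_\xi\subset\C^{1,n}$ be the isotropic line corresponding to $\xi\in B$. The map $\xi\mapsto\ell_\xi\otimes\C^p$ is $\Gamma'$-equivariant. By the uniqueness in Theorem \ref{bdry}, applied to $\Gamma'$, it agrees with $\varphi$ almost everywhere. Hence $E=\C^{1,n}\otimes\C^p$.

Now let $\gamma\in\Gamma$, and let $g\in U(E)$ represent $\rho_E(\gamma)$. Since $\varphi$ is $\Gamma$-equivariant, $(\gamma^{-1}\otimes1)g$ preserves $\ell_\xi\otimes\C^p$ for almost every $\xi$. View this operator as a $p\times p$ matrix of endomorphisms of $\C^{1,n}$. Each entry preserves almost every line $\ell_\xi$, and is therefore a scalar. So $g=\gamma\otimes u(\gamma)$, and $u(\gamma)$ is unitary because $g$ preserves the form. The form is negative definite on $E^\perp$, so $\rho(\gamma)$ acts there by a unitary operator. The equivariant embedding sends a positive line $\ell\subset\C^{1,n}$ to the positive $p$-plane $\ell\otimes\C^p$.
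\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{inv}]
We first show that for each $g\in G$ there is a nonvanishing function $j$ on $K\cup D$ such that
\begin{equation}\label{cong}
c(x,y)-c(gx,gy)\equiv\frac2\pi\big(\arg j(x)-\arg j(y)\big)\pmod\Z.
\end{equation}

In type I, represent $g$ by an operator with blocks $g_{11},g_{12},g_{21},g_{22}$. The image of a nonnegative $p$-plane meets $V$ trivially. So the $p\times p$ matrix $P_x=g_{11}+g_{12}x$ is invertible for all $x\in K$, and $gx=(g_{21}+g_{22}x)P_x^{-1}$. This depends weakly continuously on $x$. Invariance of the form gives
$$1-y^*x=P_y^*\big(1-(gy)^*(gx)\big)P_x.$$
Let $N=\ker(1-y^*x)$, and let $N'$ be the corresponding space for $(gx,gy)$. Since $x$ and $y$ are contractions, $N$ consists of the vectors $v$ with $xv=yv$ and $|xv|=|v|$. In particular $N$ is also the kernel of $1-x^*y$, and $P_x=P_y$ on $N$. Both maps send $N$ onto $N'$.

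Thus $1-y^*x$ is a nondegenerate sesquilinear form on $\C^p/N\simeq N^\perp$, with determinant $\prod_{\lambda_j\neq1}(1-\lambda_j)$. The same holds for $(gx,gy)$ on $\C^p/N'$. The two maps $\C^p/N\to\C^p/N'$ induced by $P_x$ and $P_y$ have determinants in the ratio $\det P_x/\det P_y$. Taking determinants on the quotients proves (\ref{cong}) with $j(x)=\det P_x$.

In type IV, a nonzero nonnegative vector has a nonzero component in $\R^2$. For the vector $g(\cos\theta,\sin\theta,b)$ this component depends weakly continuously on $(\theta,b)$. So $g$ acts continuously on $K$. Define $j$ by $gv(x)=j(x)v(gx)$. Then
$$h(x,y)=j(x)\overline{j(y)}\,h(gx,gy),$$
which proves (\ref{cong}) for transverse pairs. All other pairs lie in $K^2$. There (\ref{roots}) gives $c(x,y)\equiv\frac2\pi(\theta-\theta')$ modulo $\Z$, whether or not terms are omitted from the sum. Since $g$ is real, we have $\theta(x)-\theta(gx)\equiv\arg j(x)$ modulo $\pi$. This proves (\ref{cong}) in all cases.

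The number of $\lambda_j$ that are equal to $1$ is an invariant of the pair $(x,y)$. In type I it is $\dim N$. In type IV it is $0$ for transverse pairs, $2$ if $x=y\in S$, and $1$ otherwise. In particular transversality is preserved.

By (\ref{cong}) the difference $\beta(gx,gy,gz)-\beta(x,y,z)$ is an integer. The stabilizer of $o$ preserves the $\lambda_j$, and hence $\beta$. Together with the transvections along geodesics through $o$, it generates $G$. So it suffices to treat a one-parameter group $g_t$ of transvections, which is continuous in norm. The numbers $\lambda_j(g_tx,g_ty)$ vary continuously with $t$, and the number of them equal to $1$ is constant. Therefore $c(g_tx,g_ty)$ is continuous in $t$. The integer $\beta(g_tx,g_ty,g_tz)-\beta(x,y,z)$ is then continuous in $t$ and vanishes at $t=0$, so it vanishes for all $t$.
\end{proof}

\end{document}
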